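\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\pp}{\partial}
\newcommand{\GG}{\mathcal G}
\newcommand{\Gr}{\mathsf G}
\newcommand{\ve}{\varepsilon}

\title[Classification of infinite-time bubbling]{Classification of infinite-time bubbling and threshold dynamics in the critical nonlinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Omega\subset\R^n$, $n\ge5$, be any smooth bounded domain. We study all positive global solutions of
$$u_t=\Delta u+u^{\frac{n+2}{n-2}}\ \hbox{ in }\Omega\times(0,\infty),\qquad u=0\ \hbox{ on }\pp\Omega\times(0,\infty).$$
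Each of them either converges to a steady state or becomes a sum of $k$ bubbles of comparable sizes, which stay away from each other and from the boundary. In particular there are no bubble towers, as conjectured by Cort\'azar, del Pino and Musso. We also prove that every threshold solution is global, and that the data leading to $k$ bubbles have codimension at least $k$. In a star-shaped domain, for an open and dense set of initial profiles, the threshold solution blows up in infinite time at a single point, with scale $\mu(t)\sim t^{-1/(n-4)}$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Throughout, $n\ge5$, $p=\frac{n+2}{n-2}$, and $\Omega\subset\R^n$ is a smooth bounded domain. We consider positive classical solutions of
\begin{equation}\label{P}
u_t=\Delta u+u^p\ \hbox{ in }\Omega\times(0,T),\qquad u=0\ \hbox{ on }\pp\Omega\times(0,T),\qquad u(\cdot,0)=u_0,
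\end{equation}
where $T\le\infty$ is the maximal existence time. This is the $L^2$-gradient flow of
$$E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1}.$$
Global solutions have $E(u(t))\ge0$, see \cite{QS}. They need not be bounded, because energy can concentrate in the Talenti bubbles
$$U_z(x)=\mu^{-\frac{n-2}2}U\Big(\frac{x-\xi}\mu\Big),\quad z=(\mu,\xi),\qquad U(y)=\frac{\alpha_n}{(1+|y|^2)^{\frac{n-2}2}},\quad \alpha_n=(n(n-2))^{\frac{n-2}4}.$$
These are the positive solutions of $\Delta U+U^p=0$ in $\R^n$, and they all have energy $S_n=\frac1n\int U^{p+1}$. Struwe's theorem \cite{St} shows that along suitable sequences of times a global solution splits into a steady state and finitely many bubbles, see \cite{Su}. It leaves many scenarios open. Bubbles might form towers, collide, run into the boundary, or sit on top of a nonzero steady state, and the picture might depend on the sequence.

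The main examples are the threshold solutions of Ni, Sacks and Tavantzis \cite{NST}. Let $d(x)={\rm dist}(x,\pp\Omega)$, let $X$ be the space of $C^1(\bar\Omega)$ functions vanishing on $\pp\Omega$, and let $X_+$ be the open cone of those with $\inf\varphi/d>0$. For $\varphi\in X_+$, let $u_\alpha$ be the solution with datum $\alpha\varphi$, and put
$$\alpha_*(\varphi)=\sup\{\alpha>0:\ u_\alpha\hbox{ is global and tends uniformly to }0\}\in(0,\infty).$$
By \cite{NST}, $u_{\alpha_*}$ exists for all time as a weak solution. For radial data in a ball it is classical and unbounded \cite{GV}, and Galaktionov and King \cite{GK} found that it forms one bubble of scale $t^{-1/(n-4)}$. See \cite{QS2} for a recent account of threshold solutions.

Without symmetry, bubbling is governed by the Dirichlet Green function, which we normalize as $G(x,y)=\alpha_n|x-y|^{2-n}-H(x,y)$. For distinct points $q=(q_1,\dots,q_k)$ of $\Omega$, let $\GG(q)$ be the matrix
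$$\GG_{jj}=H(q_j,q_j),\qquad \GG_{ij}=-G(q_i,q_j)\quad(i\ne j).$$
When $\GG(q)$ is positive definite, Cort\'azar, del Pino and Musso \cite{CDM} constructed a solution with one bubble of scale $t^{-1/(n-4)}$ at each $q_j$. They showed that this behavior persists on a manifold of data of codimension $k$, and they conjectured that towers do not occur as $t\to+\infty$.

We prove a converse to their construction, with no assumption on the shape of the solution or of the domain. By the Perron--Frobenius theorem the least eigenvalue $\rho(q)$ of $\GG(q)$ is simple and has a positive eigenvector. Set
$$\mathcal Z_k=\{q:\ \rho(q)=0,\ \nabla\rho(q)=0\},\qquad c_1=\frac{n-2}2\int_{\R^n}U^p,\qquad c_2=\int_{\R^n}(\pp_\mu U_z)^2 .$$

\begin{theorem}\label{T1}
Let $u$ be a positive solution of \eqref{P} whose energy is bounded below. Then $T=\infty$, and one of the following holds as $t\to\infty$.
\begin{itemize}
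\item[(a)] $u(t)$ converges uniformly to a nonnegative steady state.
\item[(b)] There are $k\ge1$, $c>0$ and $C^1$ functions $\mu_j(t)\to0$, $\xi_j(t)$ such that
\begin{gather}
u=\sum_{j=1}^kU_{\mu_j,\xi_j}+\theta,\qquad \|\nabla\theta\|_{L^2(\Omega)}+\mu_1^{\frac{n-2}2}\|\theta\|_{L^\infty(\Omega)}\to0,\label{form}\\
\mu_i\ge c\mu_j,\qquad |\xi_i-\xi_j|\ge c\quad(i\ne j),\qquad d(\xi_j)\ge c .\label{sep}
\end{gather}
\end{itemize}
In case {\rm(b)}, $\GG(q)$ is positive semidefinite at every limit point $q$ of $\xi(t)$. Either $\xi(t)$ converges, or all its limit points lie in $\mathcal Z_k$. If $\GG(q)$ is positive definite at some limit point, then $\xi(t)\to q$ and
\begin{equation}\label{rate}
\mu_j(t)=\beta_jt^{-\frac1{n-4}}(1+o(1)),\qquad\hbox{where}\quad (n-4)c_1\,\beta_j^{\frac{n-6}2}\sum_i\GG_{ji}(q)\beta_i^{\frac{n-2}2}=c_2 .
\end{equation}
\end{theorem}

The second result tells which of these behaviors is seen at the threshold. By a Lipschitz graph of codimension $k$ we mean the graph of a Lipschitz map from a closed subspace of $X$ to a $k$-dimensional complement.

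\begin{theorem}\label{T2}
\begin{itemize}
\item[(i)] For every $\varphi\in X_+$, $u_{\alpha_*}$ is a global classical solution which does not tend to zero. For $\alpha>\alpha_*$, $u_\alpha$ blows up in finite time.
\item[(ii)] The data in $X_+$ which lead to $k$ bubbles lie in a countable union of Lipschitz graphs of codimension $k$.
\item[(iii)] For $\varphi$ in a dense $G_\delta$ subset of $X_+$, $u_{\alpha_*}$ either converges to a positive steady state or has exactly one bubble.
\end{itemize}
\end{theorem}

The codimension in (ii) matches that of the manifolds built in \cite{CDM}. For star-shaped domains the description takes its simplest form.

\begin{corollary}\label{C}
Let $\Omega$ be star-shaped. Every positive global solution either tends to zero or satisfies \eqref{form}--\eqref{sep} with $\xi(t)$ convergent. For $\varphi$ in an open and dense subset of $X_+$, the threshold solution blows up in infinite time at a single point $q\in\Omega$, with
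$$\mu(t)=\Big(\frac{c_2+o(1)}{(n-4)\,c_1H(q,q)\,t}\Big)^{\frac1{n-4}}.$$
\end{corollary}

We do not prove that $\xi(t)$ converges when its limit set lies in $\mathcal Z_k$, and we do not compute the rate when $\rho(q)=0$. The set $\mathcal Z_k$ is empty if $k=1$ or if $\Omega$ is star-shaped. It is also empty, for all $k$, for almost every member of a smooth family of domains $\Omega_s$ expanding with positive normal speed. Indeed $\pp_s\rho<0$ by Hadamard's formula, so $\{\rho=0\}$ is locally a graph $s=s(q)$, and Sard's theorem applies to this function.

The proof goes as follows. In \S\ref{s2} an estimate for $u_t$ in $H^{-1}$ gives Struwe's decomposition along every sequence of times. In \S\ref{s3} a localized virial inequality, from which the field produced by distant sources has been removed, keeps the bubbles away from the boundary. In \S\ref{s4} we show that all scales are comparable and derive their equations of motion. The theorems are proved in \S\ref{s5}.

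The delicate point is to follow the smallest bubble when nothing is known about the others. We show that it can shrink only when the surrounding solution is as small as its own tail. For this we apply a bounded concave function to the quotient of $u$ by the bubble. All other bubbles then appear in the linearized equation through a single term with a favorable sign. This argument is postponed to \S\ref{s6}.

We add some comments on the literature. The elliptic counterpart of \eqref{sep} goes back to Schoen; see \cite{BLR}, where $\GG$ and $\rho$ appear. For the flow in $\R^n$ with $n\ge7$, Collot, Merle and Rapha\"el \cite{CMR} classified the dynamics near one bubble. Kim and Merle treated radial solutions \cite{KM1}, and nonradial multi-bubbles under a non-collision hypothesis \cite{KM2}. Aryan \cite{Ar} obtained a continuous-in-time bubble decomposition for nonnegative solutions in $\R^n$. Wang and Wei \cite{WW} excluded finite-time type II blow-up of positive solutions at interior points for $n\ge7$, which overlaps with our assertion $T=\infty$. Infinite-time bubbling in three-dimensional domains is constructed in \cite{AdP}. Sign-changing solutions in $\R^n$ can form towers \cite{DMW}.

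We borrow several known devices: errors measured by the dissipation \cite{CMR,KM1}, corrected modulation parameters \cite{JL}, \L ojasiewicz inequalities \cite{Si} and their use near bubbles \cite{Br}, and invariant cones \cite{BJ}.

\section{Bubble resolution at all times}\label{s2}

Let $u$ be as in Theorem \ref{T1}, extended by zero outside $\Omega$. We write $\|\cdot\|_s$ for the $L^s$ norm, $\Gr$ for the Dirichlet inverse of $-\Delta$, and
$$D(t)=\|u_t\|_2,\qquad D_{-1}(t)=\|u_t\|_{H^{-1}},\qquad e(t)=\int_t^TD^2=E(u(t))-\lim_{s\to T}E(u(s)).$$
The symbol $\lesssim$ hides constants independent of time. All statements refer to $t$ close to $T$.

\begin{lemma}\label{res}
The solution is bounded in $H^1_0$, and $u_t$ converges in $H^{-1}$ as $t\to T$. Every sequence $t_l\to T$ has a subsequence along which
\begin{equation}\label{dec}
u(t_l)=u_*+\sum_{j=1}^kU_{z_j^l}+o(1)\quad\hbox{in }\dot H^1(\R^n),
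\end{equation}
where $k\ge0$, $u_*\ge0$, $\mu_j/d(\xi_j)\to0$ and
$$I:=\sum_{i\ne j}\Big(\frac{\mu_i\mu_j}{\mu_i^2+\mu_j^2+|\xi_i-\xi_j|^2}\Big)^{\frac{n-2}2}\to0 .$$
If $T=\infty$, then $u_*$ is a steady state, $\lim E(u(t))=E(u_*)+kS_n$, and $D_{-1}^2\lesssim e$.
\end{lemma}

\begin{proof}
Since $\frac1n\|\nabla u\|_2^2=E(u)+\frac1{p+1}\int uu_t$, we have $\|\nabla u\|_2\lesssim1+D_{-1}$. Differentiating the equation in time gives
$$\frac12\frac d{dt}D_{-1}^2=-D^2+p\int u^{p-1}u_t\,\Gr u_t .$$
As $n\ge5$, $\|\Gr u_t\|_{2n/(n-4)}\lesssim D$. By H\"older's inequality,
$$\Big|\frac d{dt}D_{-1}^2\Big|\lesssim(1+\|u\|_{p+1}^{p-1})D^2\lesssim(1+D_{-1}^2)D^2 .$$
Thus $D_{-1}$ and $\|\nabla u\|_2$ are bounded, and $|\frac d{dt}D_{-1}^2|\lesssim D^2$.

If $T=\infty$, then $D_{-1}^2\lesssim D^2$ is integrable. So it tends to zero and is $\lesssim e$. Hence every sequence $u(t_l)$ is a nonnegative Palais--Smale sequence, and \eqref{dec} is Struwe's theorem \cite{St}, in the form given in \cite{BC}.

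If $T<\infty$, the same H\"older inequality shows that $u_{tt}$ is square integrable up to $T$ with values in $(H^2\cap H^1_0)^*$. Since $u_t\in L^2_tL^2_x$, it follows that $u_t$ is continuous up to $T$ in $H^{-1}$. Also $u(t)\to u_*$ in $L^2$, so $E'(u(t))\to E'(u_*)$. By the Brezis--Lieb lemma, $u(t_l)-u_*$ is a weakly null Palais--Smale sequence. Its negative part tends to zero in $L^{p+1}$, and Struwe's theorem applies again.
\end{proof}

We use the standard $\ve$-regularity estimate: if $\int_{B_r}u^{p+1}$ is small at all times in $[t-r^2,t]$, then $r^{(n-2)/2}u$ satisfies uniform $L^\infty$ and scaled H\"older bounds on $B_{r/2}$ at time $t$. It follows by Moser iteration, because the potential $u^{p-1}$ is small in $L^\infty_tL^{n/2}_x$.

\begin{lemma}\label{reg}
Let $t_l\to T$, $r_l\to0$ and $x_l\in\bar\Omega$. If $r_l^{(n-2)/2}u(x_l+r_l\,\cdot\,,t_l)$ converges in $L^{p+1}_{loc}$ on an open set, then it converges locally uniformly there.
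\end{lemma}

\begin{proof}
For a cut-off $\chi$ at scale $r_l$,
$$\frac1n\int\chi u^{p+1}=\int\chi\Big(\frac{|\nabla u|^2}2-\frac{u^{p+1}}{p+1}\Big)-\frac14\int u^2\Delta\chi+\frac12\int\chi uu_t .$$
The first two terms on the right have time derivative $O(D^2+D/r_l)$, so they vary by $o(1)$ on $[t_l-r_l^2,t_l]$. The third tends to zero, since $u_t$ converges in $H^{-1}$ and $\chi u\rightharpoonup0$ in $H^1_0$. So smallness of $\int\chi u^{p+1}$ at time $t_l$ extends to that interval, and $\ve$-regularity gives equicontinuity.
\end{proof}

\begin{lemma}\label{conv}
If $k=0$ in \eqref{dec} for one sequence, then $T=\infty$ and alternative {\rm(a)} holds.
\end{lemma}

\begin{proof}
The existence time is bounded below on compact subsets of $L^{p+1}$ \cite{BCa}, so $T=\infty$. In an $H^1_0$-neighborhood of $u_*$ we have, for some $\gamma>0$,
$$|E(w)-E(u_*)|^{1-\gamma}\lesssim\|E'(w)\|_{H^{-1}}.$$
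This is clear if $u_*=0$. If $u_*>0$, then $u_*\in X_+$, and $w\mapsto w^p$ is analytic on $X_+$. So the Lyapunov--Schmidt reduction of the $C^2$ functional $E$ at $u_*$ is analytic, and the inequality follows from \cite{Ch}; see also \cite{FS}.

While $u$ stays in that neighborhood, $D\lesssim-\frac d{dt}e^\gamma$. If $u$ first left it after $t_l$ at a time $s_l$, we would therefore have $u(s_l)\to u_*$ in $L^2$. As $E(u_*)=\lim E(u(t))$, Lemma \ref{res} would give convergence in $H^1_0$, a contradiction. Hence $\int^\infty D<\infty$, and $u(t)\to u_*$ in $L^2$ and then in $H^1_0$. The convergence is uniform by $\ve$-regularity.
\end{proof}

\subsection*{The choice of the parameters}
For the rest of the proof of Theorem \ref{T1} we assume that
\begin{equation}\label{N}
k\ge1\hbox{ in \eqref{dec} for every sequence.}
\end{equation}
We do not know yet that $k$ is independent of the sequence, so we locate the bubbles one at a time.

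Fix $\zeta_0,\dots,\zeta_n\in C_c^\infty(B_1)$ which are orthogonal to $U$ and dual to the $n+1$ functions $\pp_zU_z|_{z=(1,0)}$. Put $u_z(y,t)=\mu^{(n-2)/2}u(\xi+\mu y,t)$. We call $z$ a \emph{bubble at time $t$} if
$$\mu<\mu_0,\qquad \|u_z-U\|_{L^1(B_1)}<\ve_0,\qquad \int u_z\zeta_i=0\quad(0\le i\le n).$$
Here $\ve_0$ is so small that the inverse function theorem applies to the last system, in the variable $z$.

Let $z_l$ be bubbles at times $t_l\to T$ with scales tending to zero. By \eqref{dec}, the only possible limits of $u_{z_l}$ in $L^1_{loc}$ are $0$ and the functions $U_{z'}$. The conditions above force the limit to be $U$. Conversely, each term of the sum in \eqref{dec} is asymptotic to exactly one bubble.

It follows that for $\mu_0$ small and $t_0$ close to $T$, the second condition improves to $\ve_0/2$ when $t\ge t_0$. So bubbles move along $C^1$ curves, which continue in both time directions as long as $\mu<\mu_0$ and $t>t_0$. Differentiating the orthogonality conditions gives
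\begin{equation}\label{zdot}
|\dot z|\lesssim D,\qquad \mu|\dot z|\lesssim D_{-1}.
\end{equation}
Let $m(t)$ be the least scale of a bubble at time $t$. By \eqref{N}, $m$ is positive and continuous near $T$, and $m(t)\to0$.

\section{No concentration at the boundary}\label{s3}

\begin{prop}\label{bdry}
There is $\delta_0>0$ such that $\liminf_l d(\xi_j^l)\ge\delta_0$ in every decomposition \eqref{dec}.
\end{prop}

The proof rests on the next lemma. In it we take $x_l\in\pp\Omega$ and $r_l\to0$, and rescale the solution so that $x_l=0$ and $r_l=1$. This preserves $\int D^2dt$, and the domains converge to a half-space. We write $\mathbf n$ for the inner unit normal at $0$ and $\nu$ for the outer normal field. Balls are intersected with the domain.

\begin{lemma}\label{vir}
There is $\kappa>0$ with the following property. Consider time intervals $[a_l,c_l]$ with $a_l\to T$, on which the rescaled solutions tend to zero uniformly in $B_3\setminus B_\kappa$. Then the sum $\sum|\xi_j-\mathbf n|^2$ over the bubbles in $B_1$ increases by at most $o(1)$ from $a_l$ to $c_l$.
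\end{lemma}

\begin{proof}
The constants below do not depend on $\kappa$ or $l$.

\emph{Step 1. The background.} Let $\chi$ be a cut-off equal to $1$ on $B_2$ and supported in $B_{5/2}$, and let $f(s)=s_+^p$. At each time define
$$h_0=\Gr\big((1-\chi)(u^p-u_t)\big)=(1-\chi)u-\Gr\big(2\,{\rm div}(u\nabla\chi)-u\Delta\chi\big).$$
The second expression gives $\|h_0\|_{L^\infty(B_3)}=o(1)$ and $\|\pp_th_0\|_{L^2(B_3)}\lesssim D$. By contraction there is a solution $h$ of
$$h=h_0+\Gr(\chi f(h))$$
with the same two bounds. In $B_2$ it solves $-\Delta h=f(h)$, and it vanishes on $\pp\Omega$. Elliptic estimates for $h$ and $h_t$ give
$$\|h\|_{C^1(B_1)}=o(1),\qquad\|h_t\|_{C^1(B_1)}\lesssim D .$$

Split the first expression for $h_0$ into the contributions of $u^p$ and of $u_t$, and apply the positive operator $(1-\Gr\chi h_+^{p-1})^{-1}$. We get $h=h^1+h^2$ with $h^1\ge0$ and $\|h^2\|_{L^2(B_3)}\lesssim D$. Both parts solve $-\Delta h^i=h_+^{p-1}h^i$ in $B_2$ and vanish on $\pp\Omega$. So $\|h^2\|_{C^1(B_1)}\lesssim D$. The boundary Harnack inequality and Hopf's lemma give $\|h^1\|_{C^{1,1/2}(B_1)}\lesssim\inf_{B_1}h^1/d$. Hence there is a fixed $\kappa_0<\frac14$ such that
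\begin{equation}\label{hsign}
(x-\mathbf n)\cdot\nabla h+\frac{n-2}2h\le CD,\qquad |\nabla h|\lesssim\frac{|h|}d+D\qquad\hbox{in }B_{2\kappa_0}.
\end{equation}
We take $\kappa\ll\kappa_0$ and write $A=B_{2\kappa_0}\setminus B_{\kappa_0}$.

\emph{Step 2. The field of the bubbles.} Put
$$w=u-h,\qquad \mathcal N=f(u)-f(h)-f'(h)w\ge0,\qquad \beta^2=\int_{\pp\Omega\cap\{|x|<\kappa_0\}}(\pp_\nu w)^2 .$$
On $B_3\setminus B_\kappa$ we have $\mathcal N\le o(1)|w|$. Since $w=\Gr(\chi(f(u)-f(h)-u_t))$, we can write
$$w=\Gr(\mathcal N1_{B_\kappa})+\Gr g,\qquad \|g\|_1\le o(1)\|w\|_{L^1(B_3)}+CD .$$
Let $a=\int_{B_\kappa}\mathcal N$. The bound $G(x,y)\lesssim d(y)|x-y|^{1-n}$ gives $\|w\|_{L^1(B_3)}\lesssim\kappa a+D$. The harmonic measure of $\pp\Omega\cap\{|x|<\kappa_0\}$ is at least $\frac12$ on $B_\kappa$, so $a\lesssim\beta+\|g\|_1$. Finally, $\Delta w=u_t+o(1)w$ in a neighborhood of $A$. Altogether,
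\begin{equation}\label{west}
\int_{B_1}\mathcal N\lesssim\beta+D,\qquad \|w\|_{L^1(B_3)}+\|w\|_{H^2(A)}\lesssim\kappa\beta+D .
\end{equation}

\emph{Step 3. The virial inequality.} Let $\zeta$ be a cut-off equal to $1$ on $B_{\kappa_0}$ and supported in $B_{2\kappa_0}$. Set
$$\phi=\tfrac12\zeta|x-\mathbf n|^2,\qquad \mathcal A=\nabla\phi\cdot\nabla+\tfrac{n-2}2\zeta,\qquad \mathcal F(w,h)=\frac{(w+h)_+^{p+1}-h_+^{p+1}}{p+1}-f(h)w,$$
$$\mathcal V(t)=\int\phi\Big(\frac12|\nabla w|^2-\mathcal F\Big)-\frac{n-2}4\int\zeta w^2 .$$
In $B_2$ we have $u_t=\Delta w+\mathcal F_w$ and $\mathcal F_h=\mathcal N$. Therefore
$$\dot{\mathcal V}=-\int u_t\mathcal Aw+\int h_t\mathcal Aw-\int\phi u_tw_t-\int\phi\,\mathcal Nh_t .$$
The last three terms are $O(D(\beta+D))$, by \eqref{west} and one integration by parts.

The function $\mathcal F$ is homogeneous of degree $p+1$ in $(w,h)$. So Pohozaev's computation gives
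$$-\int u_t\mathcal Aw=-\frac12\int_{\pp\Omega}(\pp_\nu w)^2\pp_\nu\phi+\int\mathcal N\mathcal Ah+O\big(\|w\|_{H^1(A)}^2\big).$$
Since $\pp_\nu\phi\ge\frac12$ for $|x|<\kappa_0$, the boundary term is at most $-\frac14\beta^2+C\|w\|^2_{H^2(A)}$. In $B_{\kappa_0}$ we have $\mathcal N\mathcal Ah\le CD\mathcal N$ by \eqref{hsign}. In $A$ we have $\mathcal N|h|\lesssim w^2$, so $\mathcal N|\mathcal Ah|\lesssim w^2/d+D\mathcal N$, and Hardy's inequality applies. Using \eqref{west} and choosing $\kappa$ small,
$$\dot{\mathcal V}\le-\tfrac14\beta^2+CD(\beta+D)+C(\kappa\beta+D)^2\le CD^2 .$$
The time integral of the right side tends to zero. By \eqref{dec}, $\mathcal V=\frac{S_n}2\sum|\xi_j-\mathbf n|^2+o(1)$ at both ends of the interval.
\end{proof}

\begin{proof}[Proof of Proposition \ref{bdry}]
We call $u^{p+1}dx/(nS_n)$ the mass, so that each bubble has mass one. Let $i$ be the largest number of bubbles which tend to $\pp\Omega$ along one sequence of times. It suffices to show that $i=0$. Indeed, if no $\delta_0$ exists, a diagonal sequence has mass at least $\frac12$ in a layer of vanishing width, and so $i\ge1$.

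Suppose that $i\ge1$. For $1\le j\le i$, let $s_j(t)$ be the width $s$ for which $\{d<s\}$ has mass $j-\frac12$, truncated at a small fixed constant. The function $\Sigma=s_1+\dots+s_i$ is positive and continuous, and $\liminf_{t\to T}\Sigma=0$. So there are $\sigma_l\to0$ and intervals $[a_l,b_l]$, $a_l\to T$, with
$$\Sigma(a_l)=2\sigma_l,\qquad\Sigma(b_l)=\sigma_l,\qquad \Sigma\le2\sigma_l\ \hbox{ on }[a_l,b_l].$$
Along any sequence of times in these intervals exactly $i$ bubbles tend to $\pp\Omega$. The sum of their distances to $\pp\Omega$ is $\Sigma+o(\sigma_l)$.

Pass to a subsequence and group these bubbles at time $a_l$. We find $K_0$ and finitely many boundary points, at mutual distances $\gg\sigma_l$, such that each bubble lies within $K_0\sigma_l$ of one of them. Rescale around each point by $r_l=K\sigma_l$, with $K$ large and fixed.

Let $c_l\le b_l$ be maximal such that each annulus $B_4\setminus B_{\kappa/2}$ has mass at most $\frac12$ during $[a_l,c_l]$. In the limit the rescaled mass is a sum of Dirac masses with integer weights, so the open annuli contain none of it. By Lemma \ref{reg}, the hypothesis of Lemma \ref{vir} holds. By continuity, the number of bubbles in each ball $B_1$ is constant on $[a_l,c_l]$.

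We add the conclusions of Lemma \ref{vir} over all groups. In rescaled coordinates $|\xi-\mathbf n|^2=1+|\xi|^2-2d(\xi)+o(1)$, and so
$$\sum_{j=1}^i|\xi_j(c_l)|^2\le\frac{iK_0^2}{K^2}-\frac2K\Big(2-\frac{\Sigma(c_l)}{\sigma_l}\Big)+o(1).$$
If $c_l<b_l$, some annulus has mass $\frac12$ at time $c_l$, and the left side is at least $\kappa^2/4-o(1)$. If $c_l=b_l$, the right side is $iK_0^2/K^2-2/K+o(1)$. Both cases are impossible for large $K$.
\end{proof}

\section{Error computations and the equations for the parameters}\label{s4}

The central estimate is the following. We prove it in \S\ref{s6}, using only \S\ref{s2} and \S\ref{s3}.

\begin{prop}\label{key}
Under assumption \eqref{N}, $T=\infty$ and $m(t)\gtrsim t^{-1/(n-4)}$. Moreover, there are times $t_l\to\infty$ such that
$$\inf\{u(x,t_l):\ d(x)\ge\delta_0/4\}\lesssim m(t_l)^{\frac{n-2}2}.$$
\end{prop}

We compare $m$ with $L(t)=\|u(t)\|_2$. Every bubble has $\mu\lesssim L$.

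Suppose that $L$ is small and $t$ is large. By Lemma \ref{res} and Proposition \ref{bdry}, there are then exactly $k$ bubbles $z_j$, where $kS_n=\lim E(u(t))$, and $d(\xi_j)\ge\delta_0/2$. We write
$$P=\Gr(-\Delta),\quad W=\sum_jPU_{z_j},\quad v=u-W,\quad \mathcal R=\Delta W+W^p,\quad \Lambda_j=\mu_j^{\frac{n-2}2},\quad |\mu|^2=\sum_j\mu_j^2 .$$
Both $I$ and $\|\nabla v\|_2$ are small.

We use three classical estimates for weakly interacting bubbles with centers in a compact set \cite{Ba,BC,Re}:
\begin{align}
E(W)&\le kS_n-cI+C|\mu|^{n-2},\label{c1}\\
\|\mathcal R\|^2_{\frac{2n}{n+2}}&\lesssim(I+|\mu|^{n-2})^{1+\frac2n},\label{c2}\\
\|\nabla v\|_2&\lesssim\|E'(u)\|_{H^{-1}}+\|\mathcal R\|_{\frac{2n}{n+2}}+I+|\mu|^{n-2}.\label{c3}
\end{align}
The last one is the invertibility of $E''(W)$ transversally to its approximate kernel. Its last two terms account for the pairings of $v$ with the rescaled $\zeta_i$, which are $O(I+|\mu|^{n-2})$ by our choice of $z_j$. We also have
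\begin{equation}\label{c4}
|E(u)-E(W)|\lesssim\|\mathcal R\|^2_{\frac{2n}{n+2}}+\|\nabla v\|_2^2 .
\end{equation}
Since $e=E(u)-kS_n\ge0$, these estimates give
\begin{equation}\label{gen}
e+I+\|\nabla v\|_2^2\lesssim|\mu|^{n-2}+D_{-1}^2 .
\end{equation}

\begin{lemma}\label{slow}
For all large $t$ we have $e\lesssim L^{n-2}$ and $u(x,t)\gtrsim L(t)^{\frac{n-2}2}d(x)$. When $L$ is small,
\begin{equation}\label{small}
I+\|\nabla v\|_2^2\lesssim L^{n-2},\qquad L\lesssim|\mu|\lesssim L .
\end{equation}
\end{lemma}

\begin{proof}
We have $e\le C(L^{n-2}+D^2)$. This follows from \eqref{gen} when $L$ is small, and is trivial otherwise.

Consider a maximal interval on which $e>2CL^{n-2}$. There $e\le-2C\dot e$, so $e$ decays exponentially. Since $L\gtrsim m\gtrsim t^{-1/(n-4)}$, the interval is bounded. So every sufficiently late interval of this kind starts at a time $s$ with $e(s)=2CL(s)^{n-2}$. On it,
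$$|L-L(s)|\le\int D\lesssim e(s)^{1/2}=o(L(s)),$$
because $n-2>2$. As $e$ is decreasing, this proves $e\lesssim L^{n-2}$.

Now \eqref{gen} and $D_{-1}^2\lesssim e$ give the first part of \eqref{small}. The second follows from $L\lesssim|\mu|+\|v\|_2$.

For $s\le t\le s+2$ we get $|L(t)-L(s)|\le(2e(s))^{1/2}=o(L(s))$. Moreover $\int u^pd\gtrsim L^{(n-2)/2}$. When $L$ is small this comes from the core of the largest bubble, and otherwise from the $H^1_0$ bound. The Dirichlet heat kernel is $\gtrsim d(x)d(y)$ for times in $[1,2]$, so Duhamel's formula gives the lower bound for $u$.
\end{proof}

Suppose now that $m\ge\kappa L$ on a late time interval, where $\kappa>0$ is fixed. Then $L\to0$. By \eqref{small} the scales are comparable and the centers are uniformly separated. Also $L=(\|U\|_2+o(1))|\mu|$.

\begin{lemma}\label{ode}
On such an interval, with $\GG=\GG(\xi(t))$ and with constants depending on $\kappa$,
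\begin{gather}
\|\nabla v\|_2\lesssim D+L^{n/2},\qquad e=\frac{c_1}{n-2}\Lambda\cdot\GG\Lambda+O(L^{n-1}+D^2),\label{en}\\
|\Lambda_j(\GG\Lambda)_j|\lesssim LD+L^{n-1}+D^2 .\label{grad}
\end{gather}
Furthermore, there are locally Lipschitz functions $\lambda_j=(1+o(1))\mu_j$ such that
\begin{equation}\label{mod}
c_2\lambda_j\dot\lambda_j=-c_1\Lambda_j(\GG\Lambda)_j+O(L^{n-1}).
\end{equation}
\end{lemma}

\begin{proof}
Write $U_j=U_{z_j}$ and $Z_j=\mu_j\pp_{\mu_j}U_j$. In a fixed neighborhood of $\xi_j$,
\begin{equation}\label{loc}
W-U_j=-(\GG\Lambda)_j+O\big(|\Lambda|(|x-\xi_j|+L)\big).
\end{equation}
In all of $\Omega$,
$$|\mathcal R|+|(\Delta+pW^{p-1})PZ_j|\lesssim|\Lambda|\sum_iU_i^{p-1}\lesssim L^{n/2}\sum_i|x-\xi_i|^{-3}.$$
The last function is $O(L^{n/2})$ in $L^{2n/(n+2)}$, so \eqref{c3} gives the bound on $v$. Expanding $E(W)$ by means of \eqref{loc}, as in \cite{BLR}, and using \eqref{c4}, we obtain the formula for $e$.

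Next we test the equation against $PZ_j$. Since $|PZ_j|\lesssim W$, the terms which are nonlinear in $v$ contribute $O(\|\nabla v\|_2^2)$. The linear terms contribute $O(L^{n/2}\|\nabla v\|_2)$. Using \eqref{loc} and $\int_{\R^n}pU_j^{p-1}Z_j=c_1\Lambda_j$, we find
$$\int u_t\,PZ_j=-c_1\Lambda_j(\GG\Lambda)_j+O(L^{n-1}+D^2).$$
This gives \eqref{grad}, because $\|PZ_j\|_2\lesssim L$.

By \eqref{zdot}, $\int W_t\,PZ_j=c_2\mu_j\dot\mu_j+O(L^{n-3}D)$ and $\|\pp_tPZ_j\|_2\lesssim D$. Since $2n-6\ge n-1$,
$$\frac d{dt}\Big(\frac{c_2}2\mu_j^2+\int v\,PZ_j\Big)=-c_1\Lambda_j(\GG\Lambda)_j+O(L^{n-1})+r_j,\qquad |r_j|\lesssim D^2 .$$
Let $b\le\infty$ be the right end of the interval, and define $\lambda_j$ by
$$\frac{c_2}2\lambda_j^2=\frac{c_2}2\mu_j^2+\int v\,PZ_j+\int_t^br_j .$$
By Lemma \ref{slow} the two corrections are $O(L^{n/2}+L^{n-2})=o(L^2)$.
\end{proof}

\begin{prop}\label{comp}
For all large $t$, $m(t)\gtrsim L(t)$.
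\end{prop}

\begin{proof}
By Proposition \ref{key} and Lemma \ref{slow}, $\limsup m/L>0$. Suppose that $\liminf m/L=0$, and fix a small $\kappa>0$. There are arbitrarily late intervals on which $m/L$ goes from $2\kappa$ to $\kappa$ and stays between these values. Lemma \ref{ode} applies on them.

On $\{d\ge\delta_0/2\}$ the function $H$ is bounded and $G$ has a positive lower bound, independently of $\kappa$. So if $\kappa$ is small, an index $j$ which minimizes $\lambda_j$ satisfies $(\GG\Lambda)_j\le-c|\Lambda|$. By \eqref{mod},
$$\frac d{dt}\log\min_j\lambda_j\ge c_\kappa L^{n-4}.$$
On the other hand, summing \eqref{mod} and using \eqref{en} with $e\ge0$,
$$\frac d{dt}\log|\lambda|\le C_\kappa\big(L^{n-3}+L^{-2}D^2\big).$$
The term $L^{-2}D^2\lesssim-e^{-2/(n-2)}\dot e$ has integral $o(1)$. Since $L\to0$, the logarithm of $\min\lambda_j/|\lambda|$ decreases by at most $o(1)$. But this ratio equals $(\|U\|_2+o(1))\,m/L$, which is halved. This is a contradiction.
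\end{proof}

\section{Final argument}\label{s5}

\subsection*{Proof of Theorem \ref{T1}}
By Lemma \ref{conv} we may assume \eqref{N}. Propositions \ref{key} and \ref{comp} give $T=\infty$ and $L\lesssim m\to0$. Then \eqref{small} and Proposition \ref{bdry} give \eqref{sep} and the $H^1$ part of \eqref{form}. The $L^\infty$ part follows from Lemma \ref{reg} with $r_l=\mu_1(t_l)$. Lemma \ref{ode} now holds for all large $t$.

\emph{Convergence of the points.} Let $q\notin\mathcal Z_k$ be a limit point of $\xi(t)$. We claim that $D\gtrsim L^{n-2}$ whenever $t$ is large and $\xi(t)$ is close to $q$.

Otherwise there is a sequence of times with $\xi\to q$, $D=o(|\Lambda|^2)$ and $\Lambda/|\Lambda|\to b$, where all $b_j>0$. By \eqref{grad}, $\GG(q)b=0$, and since $b$ is positive, $\rho(q)=0$. By \eqref{en}, $u/|\Lambda|$ converges in $H^1$ away from the $q_j$ to
$$\mathcal U=\sum_jb_jG(\cdot,q_j).$$
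Multiply the equation by $\chi\pp_iu$, where $\chi$ is a cut-off equal to $1$ near $q_j$ and vanishing near the other points and near $\pp\Omega$. The term with $u_t$ is $O(D)=o(|\Lambda|^2)$. In the limit,
$$\int\Big(\pp_i\mathcal U\,\nabla\mathcal U\cdot\nabla\chi-\frac12|\nabla\mathcal U|^2\pp_i\chi\Big)=0 .$$
This says that the regular part of $\mathcal U$ has zero gradient at each $q_j$, that is, $\nabla_q(b\cdot\GG(q)b)=0$. So $q\in\mathcal Z_k$, a contradiction. The claim is proved.

By \eqref{en} and \eqref{grad}, $e\lesssim LD+L^{n-1}+D^2$. With the claim, $e\lesssim D^{(n-1)/(n-2)}$ while $\xi$ is near $q$. Hence
$$|\dot\xi|\lesssim D\lesssim-\frac d{dt}e^{1/(n-1)}$$
there. Since $e\to0$, it follows that $\xi(t)\to q$.

\emph{The sign of $\rho$.} On $\mathcal Z_k$ we have $\rho=0$, so we may assume that $\xi(t)\to q$. Let $b$ be the positive eigenvector of $\GG(q)$. By \eqref{mod},
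$$\frac d{dt}\sum_jb_j\int_1^{\lambda_j}s^{2-\frac n2}\,ds=-\frac{c_1}{c_2}\big(\rho(q)+o(1)\big)\,b\cdot\Lambda .$$
The sum is an increasing function of each $\lambda_j$, and $\lambda_j\to0$. So it cannot be eventually increasing in $t$, and $\rho(q)\ge0$.

\emph{The rate.} Let $\rho(q)>0$. The system in \eqref{rate} has a positive solution $\beta$, found by minimization in \cite[\S2]{CDM}. Put $x_j=\lambda_j/\beta_j$. In \eqref{mod} we may replace $\mu$ by $\lambda$ and $\xi$ by $q$, with an error $o(L^{n-2})$. Since the off-diagonal entries of $\GG$ are negative, we get
$$\frac d{dt}\max_jx_j\le-\frac{1+o(1)}{n-4}\big(\max_jx_j\big)^{n-3},\qquad \frac d{dt}\min_jx_j\ge-\frac{1+o(1)}{n-4}\big(\min_jx_j\big)^{n-3}.$$
Integration gives $x_j=(1+o(1))t^{-1/(n-4)}$. \qed

\subsection*{Proof of Theorem \ref{T2}}
(i) For $\alpha<\alpha_*$, $u_\alpha$ is global, so its energy is nonnegative. By continuous dependence, the energy of $u_{\alpha_*}$ is nonnegative on its interval of existence. By Theorem \ref{T1} it is global. It does not tend to zero, since the basin of attraction of zero is open.

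Suppose that $u_\alpha$ is global for some $\alpha>\alpha_*$. By comparison, $u_{\alpha_*}\le\vartheta u_\alpha$ with $\vartheta=\alpha_*/\alpha<1$. If $u_{\alpha_*}$ converges to a positive steady state $w$, then $u_\alpha$ converges to a steady state $\tilde w>w$. This contradicts $\int w\tilde w(\tilde w^{p-1}-w^{p-1})=0$. If $u_{\alpha_*}$ has a bubble, we rescale both solutions around it and obtain $U\le\vartheta U_z$ for some $z$. This contradicts $\|U\|_{p+1}=\|U_z\|_{p+1}$.

\medskip
(ii) Fix an integer $N$. We will choose $\delta$ small in terms of $N$, and then $\ve\ll\delta^2$. For an integer $t_1$, let $\mathcal P$ be the set of data of $k$-bubble solutions which, for all $t\ge t_1$, satisfy \eqref{sep} with $c=1/N$ and
$$\mu_1^{\frac{n-2}2}\|\theta\|_\infty+|\mu|+|\mu|\max_j|\dot z_j|\le\ve .$$
By Theorem \ref{T1} and \eqref{zdot}, countably many such sets contain all $k$-bubble data.

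The operator $\Delta+pU^{p-1}$ has exactly one positive eigenvalue $\gamma_0$. Its normalized eigenfunction $Y$ decays exponentially and is orthogonal to $\pp_zU_z|_{z=(1,0)}$. Let $Y_j$ be $Y((x-\xi_j)/\mu_j)$, cut off at distance $1/(2N)$ from $\xi_j$ and normalized in $L^2$.

Take two solutions $u,\tilde u$ with data in $\mathcal P$, and put
$$w=\tilde u-u,\qquad a_j=\int wY_j,\qquad \varrho=\max_j|\tilde z_j-z_j|/\mu_j .$$
We claim that
\begin{equation}\label{cone}
\varrho(t_1)<\delta\quad\Longrightarrow\quad 2|a(t_1)|^2\le\|w(t_1)\|_2^2 .
\end{equation}

As long as $\varrho\le\delta$, we have $w_t=\Delta w+Vw$ with $|V-p\sum_jU_j^{p-1}|\le\delta'|\mu|^{-2}$. Here and below, $\delta'$ denotes quantities which tend to zero with $\delta$. Testing against $Y_j$, and against $w$ with a partition of unity at scale $1/N$, we obtain
$$\dot a_j=\frac{\gamma_0}{\mu_j^2}a_j+O\Big(\frac{\delta'}{|\mu|^2}\|w\|_2\Big),\qquad \frac12\frac d{dt}\|w\|_2^2\le\sum_j\frac{\gamma_0}{\mu_j^2}a_j^2+\frac{\delta'}{|\mu|^2}\|w\|_2^2 .$$
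So if $2|a|^2-\|w\|_2^2$ is positive at $t_1$, it stays positive and grows exponentially. Since $w$ is bounded in $L^2$, there is then a first time with $\varrho=\delta$. At that time $\|w\|_2\gtrsim\delta|\mu|$, while the orthogonality of $Y$ gives $|a|\lesssim(\delta^2+\ve)|\mu|$. This is a contradiction, and \eqref{cone} follows.

Fix a datum $u_0^*\in\mathcal P$, with associated functions $Y_j^*$ at time $t_1$. For two data in $\mathcal P$ close to $u_0^*$ we have $\varrho(t_1)\lesssim\ve$, after relabeling. By \eqref{cone}, the projection of $w(t_1)$ onto the span of the $Y_j^*$ has norm at most $\frac34\|w(t_1)\|_2$.

The time-$t_1$ map is $C^1$ from a neighborhood of $u_0^*$ in $X$ into $L^2$. Its derivative $\mathcal S$ at $u_0^*$ has dense range, by backward uniqueness for the adjoint equation. Choose $f_j\in X$ with $\mathcal Sf_j$ very close to $Y_j^*$. Then $X=X'\oplus F$, where
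$$F={\rm span}(f_1,\dots,f_k),\qquad X'=\{g:\ \mathcal Sg\perp Y_j^*\hbox{ for all }j\}.$$
If the two data differ by $g+f\in X'\oplus F$, then $w(t_1)=\mathcal Sg+\mathcal Sf+o(\|g\|+\|f\|)$. The bound on the projection gives $\|f\|\lesssim\|g\|$. So near $u_0^*$ the set $\mathcal P$ lies in a Lipschitz graph over $X'$. As $X$ is separable, (ii) follows.

\medskip
(iii) By comparison, $\alpha_*$ is continuous on $X_+$. So $X_+$ is homeomorphic to $\mathcal T\times(0,\infty)$, where $\mathcal T=\{\alpha_*=1\}$. The set $\mathcal T$ separates every small ball centered on it into two nonempty open sets. The complement in such a ball of a Lipschitz graph of codimension at least two is dense and connected. Hence such a graph meets $\mathcal T$ in a nowhere dense subset of $\mathcal T$. Now (iii) follows from (i), (ii), Theorem \ref{T1} and Baire's theorem. \qed

\subsection*{Proof of Corollary \ref{C}}
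Let $\Omega$ be star-shaped about $0$. By Pohozaev's identity there is no positive steady state.

Suppose that $q\in\mathcal Z_k$, and let $b$ be the positive null vector of $\GG(q)$. The regular part of $\mathcal U=\sum b_jG(\cdot,q_j)$ vanishes, together with its gradient, at every $q_j$. Pohozaev's identity then gives $\int_{\pp\Omega}(\pp_\nu\mathcal U)^2\,x\cdot\nu=0$, which contradicts Hopf's lemma. So $\mathcal Z_k$ is empty, and the first assertion follows from Theorem \ref{T1}.

A threshold solution has exactly one bubble if and only if its energy is below $2S_n$ at some time. This condition is open in $\varphi$, and it is dense by Theorem \ref{T2}. The rate is \eqref{rate} with $k=1$. \qed

\section{The inner problem for the smallest bubble}\label{s6}

This section proves Proposition \ref{key}.

Let $\bar\mu\to0$, and let $b$ be the first time after $t_0$ at which $m=\bar\mu/2$. Follow a bubble $z(t)$ of that scale backward in time, until its scale first equals $\bar\mu$, at a time $a<b$. Since $u$ is bounded on compact time intervals, $a$ exists and $a\to T$. On $[a,b]$ no bubble has scale less than $\bar\mu/2$.

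Rescale so that $\bar\mu$ becomes $1$, and put $R=\delta_0/(2\bar\mu)$. From now on $r=|x-\xi(t)|$, and balls are centered at $\xi(t)$. On the rescaled interval,
$$\tfrac12\le\mu\le1,\qquad |\dot z|\lesssim D,\qquad \int D^2dt=o(1).$$
By Proposition \ref{bdry}, $\bar B_R$ lies in the domain. By \eqref{dec} and Lemma \ref{reg}, $u-U_z\to0$ on every ball of fixed radius, uniformly in space and time.

\subsection*{The truncated quotient}
With $\Lambda=\mu^{(n-2)/2}$, define
$$\hat U=\frac{U_z}\Lambda=\frac{\alpha_n}{(\mu^2+r^2)^{\frac{n-2}2}},\qquad \hat Z=\frac{r^2-\mu^2}{r^2+\mu^2}\,\hat U,\qquad \mathcal L=\Delta+pU_z^{p-1}.$$
The function $\hat Z$ is a positive multiple of $\pp_\mu U_z$, so $\mathcal L\hat Z=0$. The purpose of dividing by $\Lambda$ is the improved decay
\begin{equation}\label{decay}
|\pp_z\hat U|+|\pp_z\hat Z|\lesssim\frac{\hat U}{1+r}.
\end{equation}
Let $\Gamma(s)=-(2-s)_+^3$, and set
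$$\omega=2\alpha_nR^{-n}r^2,\qquad \psi=\frac{u+\omega}{\hat U},\qquad \eta=\Gamma(\psi)-\Gamma(\Lambda).$$
Since $u\ge0$, $\eta$ is bounded, and it is constant in space for $r\ge R$. It tends to zero on fixed balls. We measure it by
$$N=\int|\Gamma''(\psi)|\,|\nabla\psi|^2\hat U^2,\qquad Q=\int\eta^2\hat U^{p+1}.$$
Since $\Gamma'^2\lesssim|\Gamma''|$ on $[0,\infty)$, Hardy's inequality gives
\begin{equation}\label{hardy}
\int\frac{\eta^2\hat U^2}{r^2}\lesssim\int|\nabla(\eta\hat U)|^2=\int\hat U^2|\nabla\eta|^2+\Lambda^{p-1}Q\lesssim N+Q .
\end{equation}

Write $\Gamma',\Gamma''$ for the derivatives evaluated at $\psi$. The chain rule gives
$$\Delta(\eta\hat U)=\Gamma'\Delta(u+\omega)+(\eta-\psi\Gamma')\Delta\hat U+\Gamma''|\nabla\psi|^2\hat U .$$
We insert $\Delta u=u_t-u^p$ and $\Delta\hat U=-\Lambda^{p-1}\hat U^p$. Where $\Gamma'\ne0$ we have $r<R$ and
$$|\Delta\omega|+|u^p-\psi^p\hat U^p|\lesssim R^{-n}+\hat U^{p-1}\omega\lesssim R^{-n}.$$
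Moreover
$$(p-1)\Lambda^{p-1}\eta+\Gamma'\,(\Lambda^{p-1}\psi-\psi^p)=O(\eta^2),$$
because the left side is bounded and vanishes to second order at $\psi=\Lambda$. We obtain
\begin{equation}\label{eq}
\mathcal L(\eta\hat U)=\Gamma'u_t-|\Gamma''||\nabla\psi|^2\hat U+O\big(R^{-n}1_{B_R}+\eta^2\hat U^p\big)\qquad\hbox{in }\R^n.
\end{equation}

\begin{lemma}\label{Q}
$Q\le CD^2+o(1)(N+R^{2-n})$.
\end{lemma}

\begin{proof}
Stereographic projection turns $\hat U^{p+1}dx$ into a multiple of the volume of $S^n$, and $\phi\mapsto\hat U^{-p}\mathcal L(\phi\hat U)$ into a multiple of $\Delta_{S^n}+n$.

Let $\zeta_i^z=\zeta_i((x-\xi)/\mu)$. Choose numbers $\tau_i=O(Q^{1/2})$ so that $\eta\hat U^p-\sum\tau_i\zeta_i^z$ is orthogonal to the functions $\pp_zU_z$, and solve
$$\mathcal L(\phi\hat U)=\eta\hat U^p-\sum_i\tau_i\zeta^z_i$$
with $\phi$ orthogonal to the kernel. Elliptic estimates on the sphere give
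$$\|\phi\|_\infty\lesssim\|\eta\|_{L^n(S^n)}=o(1),\qquad\|\phi\|^2_{H^2(S^n)}\lesssim Q .$$
The measure $\hat U^2dx$ has density comparable to the inverse fourth power of the distance to the north pole. Since $n\ge5$, Rellich's inequality gives $\int\phi^2\hat U^2dx\lesssim Q$.

On $B_1$ we have $\eta\hat U=\Gamma'(\Lambda)(u-U_z+\omega)+O(\eta^2)$. By the orthogonality conditions, $\int\eta\hat U\zeta_i^z=O(Q+R^{-n})$. Testing \eqref{eq} against $\phi\hat U$, we get
$$Q\le CDQ^{1/2}+o(1)(N+Q+R^{2-n}),$$
and the lemma follows.
\end{proof}

\begin{lemma}\label{mono}
Let $\mathcal J=\int\eta\hat U\hat Z$. Then $\mathcal J=o(1)$, and there is a fixed strictly increasing function $\Phi$ on $[\frac12,1]$ such that
$$\frac d{dt}\big(\Phi(\mu)+\mathcal J\big)\ge\frac14(N+Q)-CR^{2-n}-CD^2 .$$
\end{lemma}

\begin{proof}
Since $\hat U\in L^2$, dominated convergence gives $\mathcal J=o(1)$. Differentiating,
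$$\dot{\mathcal J}=\int\Gamma'\hat Z\,(u_t+\omega_t)-\int\psi\Gamma'\,\hat U_t\hat Z-\Gamma'(\Lambda)\dot\Lambda\int\hat U\hat Z+\int\eta\,(\hat U\hat Z)_t .$$
The term with $\omega_t$ is $O(DR^{3-n})$. Write $\psi\Gamma'(\psi)=\Lambda\Gamma'(\Lambda)+O(|\eta|)$. By \eqref{decay} and \eqref{hardy}, all terms containing $\eta$ are bounded by
$$CD\int\frac{|\eta|\hat U^2}{1+r}\lesssim D(N+Q)^{1/2}.$$
The remaining terms with $\dot z$ add up to $-\Gamma'(\Lambda)\int\hat Z\,\pp_tU_z$. By parity this equals $-\Phi'(\mu)\dot\mu$, where
$$\Phi'(\mu):=\Gamma'(\Lambda)\int\hat Z\,\pp_\mu U_z>0 .$$

It remains to bound $\int\Gamma'\hat Zu_t$ from below. Testing \eqref{eq} against $\hat Z$,
$$\int\Gamma'\hat Zu_t=\int|\Gamma''||\nabla\psi|^2\hat U\hat Z+O(R^{2-n}+Q).$$
We have $\hat Z\ge\frac12\hat U$ outside $B_2$. In $B_3$ we have $\Delta(u-U_z)=u_t+O(|u-U_z|)$, so Caccioppoli's inequality gives $\int_{B_2}|\nabla\psi|^2\lesssim Q+D^2+R^{-2n}$. Thus
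$$\int\Gamma'\hat Zu_t\ge\tfrac12N-C(Q+D^2+R^{2-n}).$$
We conclude by Lemma \ref{Q} and Young's inequality.
\end{proof}

\subsection*{Proof of Proposition \ref{key}}
Integrate Lemma \ref{mono} over the rescaled interval, on which $\mu$ goes from $1$ to $\frac12$. For some fixed $c>0$ we get
\begin{equation}\label{fin}
\int\Big(CR^{2-n}-\frac14(N+Q)\Big)\,dt\ge c .
\end{equation}

First, the rescaled interval has length $\gtrsim R^{n-2}$. In the original variables, $b-a\gtrsim\bar\mu^{4-n}$. Hence $T=\infty$, and by the definition of $b$, $m(t)\gtrsim t^{-1/(n-4)}$.

Second, \eqref{fin} provides a time at which $N+Q\lesssim R^{2-n}$. Suppose that $u\ge MR^{2-n}$ on $B_R$ at that time, where $M$ is large and fixed. Then $\psi\ge2$, and hence $\eta\ge1$, for $r\ge CM^{-1/(n-2)}R$. By \eqref{hardy}, $N+Q\gtrsim MR^{2-n}$, which is impossible for large $M$. So $\inf_{B_R}u\lesssim R^{2-n}$.

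In the original variables, the infimum of $u$ over $\{d\ge\delta_0/4\}$ is therefore $\lesssim\bar\mu^{(n-2)/2}\lesssim m^{(n-2)/2}$ at some time in $[a,b]$. Letting $\bar\mu\to0$ completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{AdP} G. Ageno, M. del Pino, \emph{Infinite time blow-up for the three dimensional energy critical heat equation in bounded domains}, arXiv:2301.10442.
\bibitem{Ar} S. Aryan, \emph{Continuous in time bubbling and soliton resolution for non-negative solutions of the energy-critical heat flow}, preprint, 2025.
\bibitem{Ba} A. Bahri, \emph{Critical points at infinity in some variational problems}, Pitman Res. Notes Math. 182, Longman, 1989.
\bibitem{BC} A. Bahri, J.-M. Coron, \emph{On a nonlinear elliptic equation involving the critical Sobolev exponent: the effect of the topology of the domain}, Comm. Pure Appl. Math. 41 (1988).
\bibitem{BLR} A. Bahri, Y.-Y. Li, O. Rey, \emph{On a variational problem with lack of compactness: the topological effect of the critical points at infinity}, Calc. Var. 3 (1995).
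\bibitem{BJ} P. Bates, C. Jones, \emph{Invariant manifolds for semilinear partial differential equations}, Dynamics Reported 2 (1989).
\bibitem{Br} S. Brendle, \emph{Convergence of the Yamabe flow for arbitrary initial energy}, J. Differential Geom. 69 (2005).
\bibitem{BCa} H. Brezis, T. Cazenave, \emph{A nonlinear heat equation with singular initial data}, J. Anal. Math. 68 (1996).
\bibitem{Ch} R. Chill, \emph{On the \L ojasiewicz--Simon gradient inequality}, J. Funct. Anal. 201 (2003).
\bibitem{CMR} C. Collot, F. Merle, P. Rapha\"el, \emph{Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions}, Comm. Math. Phys. 352 (2017).
\bibitem{CDM} C. Cort\'azar, M. del Pino, M. Musso, \emph{Green's function and infinite-time bubbling in the critical nonlinear heat equation}, J. Eur. Math. Soc. 22 (2020); arXiv:1604.07117.
\bibitem{DMW} M. del Pino, M. Musso, J. Wei, \emph{Existence and stability of infinite time bubble towers in the energy critical heat equation}, Anal. PDE 14 (2021).
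\bibitem{FS} E. Feireisl, F. Simondon, \emph{Convergence for semilinear degenerate parabolic equations in several space dimensions}, J. Dynam. Differential Equations 12 (2000).
\bibitem{GK} V. Galaktionov, J. King, \emph{Composite structure of global unbounded solutions of nonlinear heat equations with critical Sobolev exponents}, J. Differential Equations 189 (2003).
\bibitem{GV} V. Galaktionov, J. L. V\'azquez, \emph{Continuation of blowup solutions of nonlinear heat equations in several space dimensions}, Comm. Pure Appl. Math. 50 (1997).
\bibitem{JL} J. Jendrej, A. Lawrie, \emph{Two-bubble dynamics for threshold solutions to the wave maps equation}, Invent. Math. 213 (2018).
\bibitem{KM1} K. Kim, F. Merle, \emph{On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation}, Comm. Pure Appl. Math. (2025).
\bibitem{KM2} K. Kim, F. Merle, \emph{Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation}, arXiv:2601.12517.
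\bibitem{NST} W.-M. Ni, P. Sacks, J. Tavantzis, \emph{On the asymptotic behavior of solutions of certain quasilinear parabolic equations}, J. Differential Equations 54 (1984).
\bibitem{QS} P. Quittner, Ph. Souplet, \emph{Superlinear parabolic problems}, Birkh\"auser, 2007.
\bibitem{QS2} P. Quittner, Ph. Souplet, \emph{Threshold, subthreshold and global unbounded solutions of superlinear heat equations}, arXiv:2504.11813.
\bibitem{Re} O. Rey, \emph{The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent}, J. Funct. Anal. 89 (1990).
\bibitem{Si} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. 118 (1983).
\bibitem{St} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984).
\bibitem{Su} T. Suzuki, \emph{Semilinear parabolic equation on bounded domain with critical Sobolev exponent}, Indiana Univ. Math. J. 57 (2008).
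\bibitem{WW} K. Wang, J. Wei, \emph{Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation}, arXiv:2101.07186.
\end{thebibliography}

\end{document}
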